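\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathbb H}
\newcommand{\M}{\mathsf M}
\newcommand{\RF}{\mathrm{RF}\mathsf M}
\newcommand{\RP}{\mathrm{RF}_+\mathsf M}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\K}{\mathcal K}
\newcommand{\Y}{\mathcal Y}
\renewcommand{\O}{\mathcal O}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Unipotent flows and round Sierpi\'nski limit sets]{Unipotent flows on hyperbolic manifolds with round Sierpi\'nski limit sets}
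\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Ratner's orbit closure theorem for every geometrically finite hyperbolic manifold, of any dimension, whose limit set is the complement of a union of round balls with disjoint closures. It covers all connected unipotent subgroups, and shows that a horosphere of any dimension has a properly immersed submanifold as its closure. This was known in dimension three, and in the absence of cusps. In dimension three we also prove that horocycles become dense at a polynomial rate.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M=\Ga\backslash\H^d$ be a complete oriented hyperbolic manifold of dimension $d\ge3$. A \emph{$k$-horosphere} in $\M$ is the image of a $k$-dimensional affine subspace of a horosphere of $\H^d$. The case $k=1$ gives the horocycles. If $\M$ has finite volume, the closure of a $k$-horosphere is a properly immersed submanifold, by Ratner's theorem \cite{Ra} (see also Shah \cite{Sh}).

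In infinite volume, such rigidity depends on the limit set $\La$. We say that $\M$ has a \emph{round Sierpi\'nski limit set} if $\Ga$ is non-elementary and the complement of $\La$ is a union of open round balls with pairwise disjoint closures. We call these balls \emph{holes}, and allow there to be none. Geometrically finite examples arise by cutting a manifold of finite volume along a closed embedded totally geodesic hypersurface.

For convex cocompact manifolds of this kind, unipotent orbit closures were classified by McMullen--Mohammadi--Oh \cite{MMO1,MMO2} for $d=3$, and by Lee--Oh \cite{LO} for all $d$. The latter is also the setting of the recent work \cite{Mi} on arithmeticity. Cusps were treated for $d=3$ by Benoist--Oh \cite{BO} for planes, and by Kim--Lee \cite{KL} for horocycles. We prove the general case, in which an orbit can accumulate both on cusps and on closed orbits of intermediate subgroups.

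\begin{theorem}\label{t.manifold}
Let $\M$ be geometrically finite with a round Sierpi\'nski limit set, and let $\chi\subset\M$ be a $k$-horosphere, $1\le k\le d-1$. Then one of the following holds:
\begin{enumerate}
\item $\chi$ is closed.
\item $\ov\chi$ is an immersed flat torus in a compact horosphere.
\item $\ov\chi$ is a properly immersed submanifold, at constant distance from a properly immersed geodesic subspace of dimension greater than $k$ (possibly $\M$ itself).
\end{enumerate}
\end{theorem}

\subsection*{Unipotent flows on frame bundles}
Let $G=\SO^\circ(d,1)$, acting on the upper half-space with boundary $\R^{d-1}\cup\{\infty\}$. Let $n_u$ be the translation by $u\in\R^{d-1}$, and let $a_t$ be the dilation by $e^t$. We identify a subspace $E\subset\R^{d-1}$ with the group $\{n_u:u\in E\}$. It is a horospherical subgroup of a standard copy $H(E)$ of $\SO^\circ(\dim E+1,1)$, which commutes with $\SO(E^\perp)$. Up to conjugacy, the groups $E$ and $H(E)$ are all the connected subgroups of $G$ generated by unipotent elements.

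The frame bundle of $\M$ is $\Ga\backslash G$. Put $g^+=g(\infty)$, $g^-=g(0)$, and
\[
\RF=\{[g]:g^\pm\in\La\},\qquad \RP=\{[g]:g^+\in\La\}.
\]

\begin{theorem}\label{t.main}
Let $\M$ be as above, $x=[g]\in\Ga\backslash G$, and $W\subset\R^{d-1}$ a nonzero subspace.
\begin{enumerate}
\item If $g^+\notin\La$, then $xW$ is closed.
\item If $g^+$ is parabolic, then $\ov{xW}=xE$ is a compact torus, for a subspace $E\supset W$.
\item If $g^+$ is conical, then there are a subspace $E\supset W$, a vector $v\in E^\perp$ and a compact connected group $C<\SO(E^\perp)$ such that, for $L=H(E)C$, the orbit $xn_vL$ is closed and
\[
\ov{xW}=xn_vLn_{-v}\cap\RP .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t.H}
Let $\M$ be as above.
\begin{enumerate}
\item For $x\in\RF$ and $W\ne0$ we have $\ov{xH(W)}=(xL\cap\RP)H(W)$, where $xL$ is a closed orbit of a group $L=H(E)C$ as above.
\item Let $P_n$ be properly immersed geodesic subspaces of dimension at least two, each containing a complete geodesic of the convex core. Suppose that no properly immersed geodesic subspace other than $\M$ contains infinitely many of them. Then $P_n$ becomes dense in $\M$.
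\end{enumerate}
\end{theorem}

\subsection*{A polynomial rate}
Let $d=3$, so that $G=\operatorname{PSL}_2(\mathbb C)$, and write $u_s=n_s$ for $s\in\R$. Fix a finite generating set of $\Ga$ and a Riemannian metric on the space of circles. A circle has \emph{complexity at most $R$} if two non-commuting elements of $\Ga$, of word length at most $\log R$, preserve each of the disks that it bounds.

\begin{theorem}\label{t.rate}
Let $\M$ be as above, with $d=3$ and of infinite volume. There are $D,\kappa>0$ such that the following holds for every compact $\mathsf B\subset G$, all $R\ge R_0(\mathsf B)$ and all $T\ge R^D$. Let $g\in\mathsf B$ satisfy $g^\pm\in\La$, and put $x=[g]a_{-\log T}$. Then at least one of the following holds:
\begin{enumerate}
\item every point of $\RP\cap[\mathsf B]$ is within $R^{-\kappa}$ of $\{xu_s:|s|\le T\}$;
\item the circle $g(\R\cup\{\infty\})$ is within $R^D/T$ of a circle of complexity at most $R$.
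\end{enumerate}
\end{theorem}

\begin{remark}
Suppose a circle meets $\La$ in at least two points and, for some $N$ and all large $R$, is at distance at least $R^{-N}$ from the circles of complexity at most $R$. Take $T=R^{D+N+1}$. It follows that the disk of radius $t$ in the corresponding plane is $e^{-\kappa't}$-dense in any given compact part of $\M$, for some $\kappa'>0$ and all large $t$. There are only $R^{O(1)}$ circles of complexity at most $R$. So the distance condition holds outside a set of circles of Hausdorff dimension zero.
\end{remark}

\subsection*{On the proof}
The outline of the proof of Theorem \ref{t.main} is that of Lee--Oh \cite{LO}: find a closed orbit in the closure, and then enlarge it by the polynomial drift of Margulis \cite{Ma}. The relatively minimal sets come from \cite{MMO1}. No measure classification is used.

In \cite{KL}, closures that meet a compact horosphere need a separate analysis. Here they never have to be considered. We construct a compact set $\K$, invariant under the frame flow, to which horospheres return at every scale (Lemma \ref{l.K}). The construction is a game of the kind used by Dani \cite{Da} to produce bounded orbits. All limits of horospheres are then taken at frames with bounded forward geodesics. The same game produces Cantor measures that stay out of the cusps. For these, an avoidance theorem in the style of Dani--Margulis \cite{DM} has a short proof (Lemma \ref{l.avoid}; compare \cite{KLW}).

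For lattices, polynomial rates are due to Lindenstrauss--Mohammadi \cite{LM} and Lindenstrauss--Mohammadi--Wang \cite{LMW}, after which Theorem \ref{t.rate} and our closing lemma are modelled. Those proofs average over Lebesgue measure on the horocycle, most of which leaves every compact set in our situation. We return to the drift argument, whose earlier effective form \cite{LMa} gives logarithmic rates. We apply it only a bounded number of times, each time to a whole family of close returns. The drifts add up, and a theorem of Rossi--Shmerkin \cite{RS} shows that their sums fill an interval.

\subsection*{Open questions}
We do not obtain a rate for $d\ge4$. For non-arithmetic $\Ga$, we do not know whether the circle in Theorem \ref{t.rate}(2) can be taken to have a closed orbit. Limit sets whose holes are not round are not treated here.

\subsection*{Structure of the paper}
\begin{itemize}
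\item Sections \ref{s.groups} and \ref{s.mfd} contain the notation and the geometry of $\M$.
\item Section \ref{s.rec} is about recurrence and avoidance.
\item Section \ref{s.min} studies minimal sets.
\item Theorems \ref{t.manifold}--\ref{t.H} are proved in Section \ref{s.class}.
\item Theorem \ref{t.rate} is proved in Sections \ref{s.poly} and \ref{s.rate}.
\end{itemize}

\section{Subgroups of $\SO^\circ(d,1)$}\label{s.groups}

Let $o=(0,1)\in\H^d$ and $A=\{a_t\}$. The conjugate of $n_c$ by the inversion in the unit sphere is
\[
n_c^-(u)=\frac{u+|u|^2c}{Q_c(u)},\qquad Q_c(u)=1+2\langle u,c\rangle+|c|^2|u|^2 .
\]
Its derivative at $u$ has norm $1/Q_c(u)$. We have $a_tn_ua_{-t}=n_{e^tu}$ and $a_tn^-_ca_{-t}=n^-_{e^{-t}c}$.

For a subspace $E$, put $\wh E=E\cup\{\infty\}$. Its stabilizer in $G$ has identity component $H(E)\times\SO(E^\perp)$. To view a set \emph{in $g$-coordinates} means to apply $g^{-1}$ to it. For $t\ge0$, we call $yn_wa_{-t}$ a \emph{descendant} of $y$ at \emph{depth} $t$.

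\subsection*{Equations of spheres and horoballs}
In the hyperboloid model, a sphere $q$ of codimension $j$ is cut out by $j$ orthonormal spacelike vectors. Pairing these with the null vector of $g(u)$ gives an $\R^j$-valued polynomial
\[
F_{g,q}(u)=F_0+F_1u+F_2|u|^2,
\]
well defined up to $\mathrm O(j)$, which is the equation of $q$ in $g$-coordinates. We normalize it so that $F_{g,g\wh E}$ is the projection onto $E^\perp$. Then $\sinh d(go,\hull q)=|F_0+F_2|$, and $g^+\in q$ exactly when $F_2=0$.

A horoball $q$ is given by a null vector, and has a scalar polynomial $F_{g,q}\ge0$ of the same form. Here $\log(F_0+F_2)$ is the signed distance from $go$ to $q$, and $q$ is based at $g^+$ exactly when $F_2=0$. In both cases
\begin{equation}\label{e.F}
F_{gn_wa_{-t},q}(u)=e^tF_{g,q}(w+e^{-t}u).
\end{equation}

For a polynomial $p$ on a subspace $W$, let $\|p\|_r$ be its supremum on the ball of radius $r$. All degrees will be bounded, so $\|pp'\|_r\asymp\|p\|_r\|p'\|_r$, and $p$ has Lipschitz constant $O(\|p\|_r/r)$ on this ball. For a horoball, $\|F|_W\|_1\asymp F_0+F_2$.

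\section{Hyperbolic manifolds}\label{s.mfd}

From now on $\Ga$ is torsion-free and geometrically finite, with a round Sierpi\'nski limit set. Every limit point is conical or bounded parabolic, and the parabolic points are countable \cite{Bo}. We fix a $\Ga$-invariant family of disjoint \emph{cusp horoballs} at the parabolic points. Outside them, the convex core is compact. A frame $[g]$ is called \emph{conical} if $g^+$ is.

\begin{lemma}\label{l.cusp}
Every parabolic point has rank $d-1$. The boundary of the convex core is compact, and the hyperplanes over distinct holes are uniformly far apart.
\end{lemma}

\begin{proof}
Let $\infty$ be parabolic. If its rank were smaller than $d-1$, then $\La-\{\infty\}$ would lie in a slab. The two sides of the slab would lie in distinct holes, whose closures meet at $\infty$. So the stabilizer of $\infty$ contains a lattice of translations. The holes are disjoint and are permuted by this lattice, so they are balls of bounded radius. Hence the boundary of the core misses a neighborhood of each cusp, and is compact. The last claim follows, since the holes have disjoint closures.
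\end{proof}

The next lemma is a form of the thickness property of \cite[Lemma 9.2]{MMO1}.

\begin{lemma}\label{l.thick}
Let $y\in\RF$, $r>0$, and let $p$ be a polynomial of degree at most $6$ on a subspace $W\neq0$. There is $w\in W$ with $|w|\le r$, $yn_w\in\RF$ and $|p(w)|\gg\|p\|_r$.
\end{lemma}

\begin{proof}
Use coordinates in which $0,\infty\in\La$, and let $e$ be a unit vector. If both segments $\pm[r'/k,r']e$ miss $\La$, they lie in holes. These are distinct, because holes are convex and omit $0$. For a large constant $k$ this contradicts Lemma \ref{l.cusp}. Using several values of $r'$, we find seven points of $\La$ on $[-r,r]e$ at mutual distances $\gg r$. Choose $e\in W$ so that $\|p\|_r$ is attained on this segment, and interpolate.
\end{proof}

Let $S$ be a sphere of positive dimension with at least two points in $\La$. By Lemma \ref{l.thick}, each proper subsphere or point of $S$ meets $S\cap\La$ in a nowhere dense set. Baire's theorem gives:
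\begin{equation}\label{e.baire}
\begin{gathered}
\text{the conical points lying on none of countably many}\\
\text{given proper subspheres of $S$ are dense in $S\cap\La$.}
\end{gathered}
\end{equation}

\subsection*{Closed spheres}
A sphere $S$ of positive dimension is \emph{closed} if it contains a conical point, and each compact subset of $\H^d$ meets only finitely many of the sets $\hull(\gamma S)$, $\gamma\in\Ga$. The whole boundary sphere is closed, and so is the boundary of each hole.

\begin{lemma}\label{l.closed}
The stabilizer in $\Ga$ of a closed sphere $S$ is non-elementary, with limit set $S\cap\La$. There are countably many closed spheres. Two closed spheres through a conical point have a second common point.
\end{lemma}

\begin{proof}
Let $\xi\in S\cap S'$ be conical. Choose $\gamma_n\in\Ga$ carrying a divergent sequence on a ray to $\xi$ into a compact set. Along a subsequence, $\gamma_nS$ and $\gamma_nS'$ are constant. So $\xi$ is a conical limit point of the common stabilizer of $S$ and $S'$. That group then has a second limit point, which lies in $S\cap S'$. Take $S'=S$ and use \eqref{e.baire} to get the first claim. Finally, $S$ is spanned by finitely many fixed points of elements of $\Ga$.
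\end{proof}

Let $x=[g]$ be conical and $W\ne0$. In $g$-coordinates, the closed spheres through $g^+$ are affine subspaces. Consider those whose direction contains $W$. By Lemma \ref{l.closed}, the intersection of two of them is another one. So there is a smallest, and we denote its direction by $E(x,W)$. It does not change when $x$ is replaced by $xn_u$.

Let $S=g\wh E$ be a closed sphere and $\Delta=g^{-1}\operatorname{Stab}_\Ga(S)g$. Project $\Delta\cap(H(E)\times\SO(E^\perp))$ to the second factor, and let $C$ be the identity component of the closure of the image. Put
\[
L=H(E)C,\qquad \Y=[g]L\cap\RP .
\]
Then $\Delta\cap L$ has finite index in $\Delta$ and projects densely to $C$. As $S$ is closed, $[g]L$ is closed and embedded.

\section{Recurrence and avoidance}\label{s.rec}

Fix a subspace $W\ne0$. For $y=[g]$, call $F_0+F_2$ the \emph{size} of a cusp horoball at $y$. At most one has size less than $1$. Let $\omega(y)$ be the minimum of $1$ and all these sizes. The sets $\{y\in\RF:\omega(y)\ge\ep\}$ are compact.

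Choose a small $c_0>0$, and then a large $t_0$. A \emph{step} from $y\in\RF$ is a frame $yn_wa_{-t_0}\in\RF$, where $w\in W$ and $|w|\le1/4$, subject to one rule. If a cusp horoball has size less than $1$ at $y$, then its polynomial must satisfy
\[
F(w)\ge c_0(F_0+F_2).
\]
A \emph{path} from $y=y_0$ is an infinite sequence of steps $y_{j+1}=y_jn_{w_j}a_{-t_0}$. Its \emph{endpoint} is $w=\sum_je^{-jt_0}w_j$. We have $|w|\le1/2$ and $yn_w\in\RF$. The frame $yn_wa_{-t}$ is at bounded distance from $y_j$ when $jt_0\le t\le(j+1)t_0$.

\begin{lemma}\label{l.path}
Let $y\in\RF$.
\begin{enumerate}
\item Given a polynomial $p$ of degree at most $4$ on $W$, there is a step from $y$ such that every path beginning with it has $|p(w)|\gg\|p\|_1$ at its endpoint.
\item There is $\ep_1>0$ such that $\omega(y_j)\ge\min(\frac12c_0e^{jt_0}\omega(y),\ep_1)$ along every path. A step from $\Omega=\{y\in\RF:\omega(y)\ge\ep_1\}$ lies in $\Omega$.
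\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l.thick} to $pF$, or to $p$ if no horoball has size less than $1$. The constant there does not depend on $t_0$, and later steps move $w$ by at most $e^{-t_0}$. This proves (1).

For the same reason, the rule and \eqref{e.F} show that a horoball of size $s<1$ at $y_i$ has size at least $\frac12c_0e^{(j-i)t_0}s\ge s$ at each later $y_j$. A horoball of size at least $1$ at $y_i$ has size at least a constant $\ep_1$ at $y_{i+1}$. These two facts give (2).
\end{proof}

Let $\K^+$ be the set of frames $yn_wa_{-t}$, where $y\in\Omega$, $w$ is the endpoint of a path from $y$, and $t\ge0$. It suffices to use $t\le t_0$, so $\K^+$ is compact. Put $\K=\bigcap_{t\ge0}\K^+a_{-t}$. This set is compact and $A$-invariant, so its frames are conical.

\begin{lemma}\label{l.K}
\begin{enumerate}
\item Let $y\in\K^+$ and $r\le1$, and let $p$ have degree at most $4$. There is $w\in W$ with $|w|\le r$, $yn_w\in\K^+$ and $|p(w)|\gg\|p\|_r$. The same holds for $\K$, for all $r>0$.
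\item If $z\in\RF$, then $\ov{zWA}$ meets $\K$. If $z$ is also conical, then $\ov{zW}$ meets $\K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $y=y_0n_{w'}a_{-t}$, and let $j\ge0$ be least with $e^{t-jt_0}\le r$. Change the path after $y_j$, using Lemma \ref{l.path}(1). If $y\in\K$, apply this to $ya_t$ with radius $re^{-t}$, and let $t\to\infty$.

(2) Every path enters $\Omega$, which gives the first claim. If $z$ is conical, take $t_n\to\infty$ with $za_{t_n}$ bounded. Paths from $za_{t_n}$ enter $\Omega$ after boundedly many steps. So $zW$ meets $\K^+a_{-t_n+O(1)}$.
\end{proof}

\subsection*{Cantor measures}
Let $W$ be a line $U=\R e$. By Lemma \ref{l.path}(1), each frame of $\RF$ has two steps whose parameters differ by $\gg1$. Choosing between them at random gives a \emph{Cantor measure} $\sigma$ on the endpoints. A cylinder $J$ of generation $j$ has mass $2^{-j}$ and lies in an interval $I_J$ of radius $e^{-jt_0}$. Its two children are $\gg e^{-jt_0}$ apart. Put $\vartheta=(\log2)/t_0$. For a vector-valued polynomial $p\neq0$ of degree at most $2$,
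\begin{equation}\label{e.good}
\sigma\{s\in J:|p(s)|\le\ep\sup\nolimits_{I_J}|p|\}\ll\ep^{\vartheta/2}\sigma(J),
\end{equation}
because this set lies in two intervals of length $O(\ep^{1/2}|I_J|)$.

\begin{lemma}\label{l.avoid}
Let $x_n=[g_n]\in\RF$, $T_n\to\infty$ and $m\ge1$. Suppose that
\begin{equation}\label{e.hyp}
\min_{\gamma\in\Ga}\|F_{g_n,\gamma q}|_U\|_{T_n}\to\infty
\end{equation}
whenever $q$ is a cusp horoball or a closed sphere of dimension less than $m$. Let $p_n$ be polynomials of degree at most $2$ on $U$. Then, along a subsequence, there are $|s_n|\le T_n$ with $|p_n(s_n)|\gg\|p_n\|_{T_n}$ such that $x_nn_{s_ne}$ converges to a conical frame $z\in\RF$ with $\dim E(z,U)\ge m$. The implied constant depends only on $\Ga$.
\end{lemma}

\begin{proof}
Let $\sigma_n$ be a Cantor measure for $x_na_{\log T_n}$, dilated by $T_n$. By \eqref{e.hyp}, $T_n\omega(x_na_{\log T_n})\to\infty$. So Lemma \ref{l.path}(2) gives $\ell_n\to\infty$ such that the frames
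\[
x_nn_{se}a_h\qquad(s\in\operatorname{supp}\sigma_n,\ h\le\ell_n)
\]
lie in a fixed compact subset of $\RF$.

Fix a closed sphere $q$ of dimension less than $m$, and an integer $h\ge0$. Call $s\in\operatorname{supp}\sigma_n$ \emph{bad} for $(q,h)$ if, for some $\gamma$, the polynomial $F=F_{g_n,\gamma q}|_U$ satisfies $|F|\le e^{h/2}$ on $[s-e^h,s+e^h]$. We claim that for large $n$ the bad set has measure $O_q(e^{-\vartheta h/4})$.

Given such $s$ and $\gamma q$, let $J$ be the largest cylinder containing $s$ with $\sup_{I_J}|F|\le e^h$. Then $|I_J|\gg e^h$. By \eqref{e.hyp}, $J$ is not the whole Cantor set when $n$ is large, so $\sup_{I_J}|F|\gg e^h$. By \eqref{e.good}, the points of $J$ that are bad on account of $\gamma q$ have measure $O(e^{-\vartheta h/4})\sigma_n(J)$.

For a fixed sphere $\gamma q$, these maximal cylinders are disjoint. If $s'\in J$, then \eqref{e.F} shows that $\hull(\gamma q)$ passes within bounded distance of $g_nn_{s'e}a_ho$. This point lies over a fixed compact set, so $s'$ belongs to such cylinders for only $O_q(1)$ spheres $\gamma q$. Summing over all the cylinders proves the claim.

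List the closed spheres of dimension less than $m$ as $q_1,q_2,\dots$. Choose $h_j$ so that the bounds for all pairs $(q_j,h)$ with $h\ge h_j$ add up to less than $1/2$. By \eqref{e.good} and a diagonal argument, we can choose $s_n\in\operatorname{supp}\sigma_n$ with $|p_n(s_n)|\gg\|p_n\|_{T_n}$ so that, for each of these pairs, $s_n$ is eventually not bad.

Let $z$ be a limit of $x_nn_{s_ne}$. Its $A$-orbit is bounded, so it is conical. If $\dim E(z,U)<m$, the polynomial at $z$ of a translate of some $q_j$ is constant on $U$. Then, for each large $h$, the point $s_n$ is eventually bad for $(q_j,h)$. This is a contradiction.
\end{proof}

\section{Minimal sets and unipotent blowup}\label{s.min}

Fix a closed sphere $g\wh E$, with $L$ and $\Y$ as in Section \ref{s.mfd}, and a subspace $0\ne W\subset E$. Put $V=E\cap W^\perp$ and $M'=\SO(E)\times C$. A conical frame $z\in\Y$ is \emph{generic} if $E(z,W)=E$.

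If $z$ is generic, then $zW$ meets $\RF$. Otherwise, in $z$-coordinates, $W$ lies in a hole, which must be a half-space. Its boundary is a closed sphere whose direction contains $W$, and hence $E$. Then all of $E$ lies in the hole, contrary to Lemma \ref{l.closed}.

A closed $W$-invariant set $Y\subset\Y$ is \emph{minimal} if it contains a conical frame, and the $W$-orbit of each conical frame of $Y$ is dense in $Y$. If $\ell\in EAM'$ normalizes $W$, then $Y\ell$ is also minimal. So $Y\ell=Y$ as soon as the two sets share a conical frame.

We shall use the following identity. An element $k\in L$ near the identity can be written as $k^{-1}=n_\zeta ma_\tau n_c^-$, with $\zeta,c\in E$ and $m\in M'$. For $w\in W$ with $|w||c|\le1/10$, write $k^{-1}(w)=w'+v'$ with $w'\in W$ and $v'\in V$. Then
\begin{equation}\label{e.drift}
kn_{w'}=n_w\,b\,n_{-v'},
\end{equation}
where $b$ fixes $0$. Its dilation factor is $e^{-\tau}Q_c(w)$, its rotation part is within $O(|w||c|)$ of $m^{-1}$, and its $n^-$-part is $O(|c|)$. Moreover $v'=P_k(w)/Q_c(w)$, where
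\[
P_k(w)=Q_c(w)\zeta_V+e^\tau\big(m(w+|w|^2c)\big)_V
\]
and the subscript denotes projection to $V$. The polynomial $P_k$ vanishes identically exactly when $k\wh W=\wh W$.

\begin{lemma}\label{l.min}
Let $X\subset\Y$ be a closed $W$-invariant set containing a conical frame, all of whose conical frames are generic. Then $X$ contains a minimal set $Y$. Either $Y$ is invariant under a line in $V$, or some $Yn_v$ with $v\in V$ is invariant under a one-parameter group $d_t=a_tm_t$, where $m_t\in M'$ preserves $W$.
\end{lemma}

\begin{proof}
By Lemma \ref{l.K}(2), the $W$-orbit closure of each conical frame of $X$ meets $\K$. Zorn's lemma gives a smallest closed $W$-invariant subset $Y\subset X$ meeting $\K$, and it is minimal.

Take $y_0\in Y\cap\K$ and $w_n\to\infty$ in $W$ with $y_0n_{w_n}\in\K$. We may assume that $y_0n_{w_n}=yk_n$, where $y\in Y\cap\K$ and $k_n\to e$ in $L$.

Suppose that all $k_n$ with $n$ large fix $\infty$. Then $n_{w_j}k_j^{-1}k_nn_{-w_n}$ stabilizes $y_0$, fixes $\infty$, and has dilation factor close to $1$. The stabilizer of a conical point is trivial or generated by a loxodromic element. So this element is trivial for large $j,n$, and $w_n$ is bounded, which is false. Hence we may assume that the vector $c_n$ attached to $k_n$ is nonzero.

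Write $P_n=P_{k_n}$ and $Q_n=Q_{c_n}$. Given a small $\ep>0$, define $T_n\to\infty$ by
\[
\max(T_n|c_n|,\|P_n\|_{T_n})=\ep .
\]
Pass to a subsequence along which these two quantities tend to $r$ and $r'$. The coefficient of $|w|^2$ in $P_n$ is $O(T_n^{-2})$, which gives $T_n|(c_n)_V|\to0$. Hence $\|Q_n-1\|_{T_n}\asymp r+o(1)$.

Apply Lemma \ref{l.K}(1) to the product of $Q_n-1$ and the largest component of $P_n$ (omitted if $P_n=0$). We obtain $w\in W$ with $|w|\le T_n$ and $yn_w\in\K$, at which $|Q_n-1|$ and $|P_n|$ are both comparable to their suprema.

Now pass to the limit in \eqref{e.drift}. We obtain $y'\in Y\cap\K$ and $\ell_\ep=b\,n_{-v'}$ with $y'\ell_\ep\in Y$. Here $b\in AM'$ has logarithmic dilation $\asymp r$ in absolute value and rotation part $O(r)$, while $|v'|\asymp r'$. The derivative of $P_n/Q_n$ is $O(1/T_n)$, so $b$ preserves $W$. Therefore $Y\ell_\ep=Y$.

The stabilizer of $Y$ is a closed group, so its Lie algebra contains a nonzero limit of $\ep^{-1}\log\ell_\ep$ as $\ep\to0$. If $r/\ep\to0$, this limit lies in $V$. Otherwise we may assume that it has a nonzero $A$-component. It then has a fixed point in $V$, and conjugation by the corresponding translation gives $d_t$.
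\end{proof}

The next proposition is the horospherical case. When $C$ is trivial it is known \cite{Dal,Fe,Wi}. The proof uses the transitivity group of Brin \cite{Br}.

\begin{proposition}\label{p.horo}
If $z\in\Y$ is conical, then $\ov{zE}=\Y$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{l.min} with $W=E$, to get a minimal set $Y\subset\ov{zE}$ invariant under some $d_t$. The closed set $YM'$ is invariant under $EAM'$. Since $\Delta\cap L$ acts minimally on its limit set, $YM'=\Y$.

Let $\Sigma$ be the stabilizer of $Y$ in $AM'$. It contains $d_t$, so $\Sigma\backslash AM'$ is compact and carries an $AM'$-invariant metric. For conical $y\in Y\ell$, put $f(y)=\Sigma\ell$. The map $f$ is well defined, $E$-invariant and $AM'$-equivariant. It is continuous on conical frames, because its graph is closed. It suffices to show that $\Sigma\backslash AM'$ is a point.

Let $y\in\K\cap\Y$ and $c\in E$, with $yn_c^-$ conical. The frames $ya_{-t}$ and $yn_c^-a_{-t}$ converge, along a sequence $t\to\infty$, to one frame of $\K$. Their images under $f$ stay at constant distance. Hence $f(yn_c^-)=f(y)$.

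Now let $u\in E$ be small with $yn_u\in\K$, and let $c$ be small too. Write
\[
n_c^-n_{u'}=n_un_{c'}^-\,\ell(u,c),\qquad\ell(u,c)\in A\SO(E).
\]
By the previous paragraph, $\ell(u,c)$ fixes $f(y)$. Up to sign, $\log\ell(u,c)$ is the bracket of $\log n_u$ and $\log n_c^-$, with error $o(|u||c|)$.

The limiting directions of the admissible $u\to0$ span $E$, by Lemma \ref{l.K}(1). So do those of the admissible $c\to0$, by \eqref{e.baire} and Lemma \ref{l.thick} for the reversed frame. The corresponding brackets span the Lie algebra of $A\SO(E)$. Thus this normal subgroup of $AM'$ fixes $f(y)$, and so acts trivially.

Consequently, for $h\in H(E)$, the value $f([gh])$ depends only on $h^+$. It is unchanged by the elements $n_c^-$ above, so it is constant. This constant is fixed by the projection of $\Delta\cap L$ to $C$, which is dense. As $C$ acts transitively on $\Sigma\backslash AM'$, that space is a point.
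\end{proof}

\begin{proposition}\label{p.generic}
Let $X$ be as in Lemma \ref{l.min}, and suppose $W\ne E$. Then $X$ contains $yW'$ for a conical frame $y$ and a subspace $W\subsetneq W'\subset E$.
\end{proposition}

\begin{proof}
It suffices to show that $Y$ is invariant under a line in $V$. So we may assume that $Z=Yn_v$ is invariant under $d_t$. The conical frames of $Z$ are generic, so $Z$ meets $\K$. Let $Z'$ be the set of $z\in Z$ for which there are $k_n\to e$ in $L$ with $zk_n\in Z$ and $k_n\wh W\ne\wh W$. It is closed and invariant under $W$ and $d_t$.

\emph{Case 1: $Z'$ meets $\RF$.} By Lemma \ref{l.K}(2), $Z'$ contains a conical frame, so $Z'=Z$. Take $y\in Z\cap\K$ and $k_n$ as above. Choose $|w|\le1$ with $yn_w\in\K$ and $P_{k_n}(w)\ne0$. In \eqref{e.drift} we have $b\to e$ and $v'\to0$. Define $t$ by $e^t|v'|=1$. Then
\[
(yn_wd_{-t})\,(d_tbd_{-t})\,(d_tn_{-v'}d_{-t})\in Z .
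\]
The first factor lies in $Z\cap\K M'$, and the second tends to $e$. So $Zn_{v_1}=Z$ for a unit vector $v_1\in V$. Conjugating by $d_t$, we see that the stabilizer of $Z$ in $V$ is not discrete. It therefore contains a line.

\emph{Case 2: $Z'$ misses $\RF$.} Take $[h]\in Z\cap\K$ and put $S=h\wh W$. We show that $S$ is closed. This gives $E([h],W)=W$, which contradicts genericity.

By compactness, only finitely many spheres $h'\wh W$ occur with $[h']\in Z\cap\RF$ and $h'$ in a given compact set. Every point of $\hull(S\cap\La)$ is at bounded distance from a geodesic joining $h^+$ to another point of $S\cap\La$. These geodesics carry the frames $hn_wd_t$. So the translates of $\hull(S\cap\La)$ are locally finite.

The rest of $\hull S$ consists of half-spaces over the holes that $S$ crosses. Their boundaries lie in $\hull(S\cap\La)$, over the compact boundary of the core. By local finiteness, $S$ crosses holes at only finitely many different angles. Hence a point of $\hull S$ at bounded distance from $\hull\La$ is at bounded distance from $\hull(S\cap\La)$. So $S$ is closed.
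\end{proof}

\section{The classification}\label{s.class}

\begin{theorem}\label{t.ind}
If $x$ is conical and $W\ne0$, then $\ov{xW}=\ov{xE}$ for $E=E(x,W)$.
\end{theorem}

\begin{proof}
We use induction on $\dim E-\dim W$, and may assume that it is positive. After translating $x$, we may assume that $x=[g]$ with $g\wh E$ closed. Put $X=\ov{xW}\subset\Y$. By Proposition \ref{p.horo}, it suffices to find a conical $z$ with $zE\subset X$. If all conical frames of $X$ are generic, this follows from Proposition \ref{p.generic} and the induction hypothesis.

Otherwise, by induction, $X$ contains an orbit $z_1E_1$, where $z_1$ is conical, $W\subset E_1\subsetneq E$, and $E(z_1,E_1)=E_1$. Choose such an orbit with $m=\dim E_1$ maximal. Translating $X$ by an element of $E$, we may assume that $z_1=[g_1]$ with $S_1=g_1\wh E_1$ closed.

By Proposition \ref{p.horo} and \eqref{e.baire}, $X$ contains a conical frame $y=[h]\in\RF$ such that $h\wh E_1=S_1$ and $h^+$ lies on no closed sphere of dimension less than $m$. As there are countably many closed spheres, we can choose a line $U=\R e\subset W$ with $E(x,U)=E$.

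\medskip
\emph{Step 1: a large translate of a closed orbit.} Take points of $xW$ converging to $y$. Translate them by vectors tending to $0$, to obtain frames $x_n=[g_n]\in\RF$ with $g_n\to h$. Every limit of points of $x_nU$ lies in $X$.

The polynomials $F_n=F_{g_n,S_1}$ converge to the projection $\operatorname{pr}$ onto $E_1^\perp$. The restriction $F_n|_U$ is not constant, since otherwise $S_1$ would pass through $g_n^+$ in the direction $U$, giving $\dim E(x,U)\le m$. Given $r>0$, define $T_n\to\infty$ by $\|F_n|_U\|_{T_n}=r$.

Condition \eqref{e.hyp} holds. Indeed, if it failed for $q$, local finiteness would give a fixed translate of $q$ whose coefficient $F_2$ at $g_n$ tends to $0$. Then $h^+$ would be parabolic, or would lie on a closed sphere of dimension less than $m$.

Lemma \ref{l.avoid} gives a conical limit $z_r\in X\cap\RF$ of frames $x_nn_{s_ne}$, with $\dim E(z_r,U)\ge m$. The quadratic coefficient of $F_n$ is $O(r/T_n^2)$. So we may assume that
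\[
F_n(s_ne+\cdot)\to v_r+\operatorname{pr},\qquad v_r\in E_1^\perp,\quad|v_r|\asymp r .
\]
By local finiteness, $E_1-v_r$ is a closed sphere in $z_r$-coordinates. Therefore $E(z_r,W)=E_1$. By induction and Proposition \ref{p.horo},
\[
\ov{z_rW}=\Y_rn_{v_r}\subset X,
\]
where the set $\Y_r$ is invariant under $A$ and $E_1$.

\medskip
\emph{Step 2: a new direction.} By Lemma \ref{l.K}(2), there is $z'_r\in\K\cap\Y_rn_{v_r}$. For $u\in E_1$ and $\alpha\in\R$,
\[
z_r'\,n_u\,n_{(e^\alpha-1)v_r}\,a_\alpha=(z_r'n_{-v_r})\,n_ua_\alpha\,n_{v_r}\in X .
\]
Let $r\to\infty$ along a sequence for which $z'_r\to z\in\K$ and $v_r/|v_r|\to e'$. Take $e^\alpha=1+t/|v_r|$, with $t\in\R$ fixed. We obtain $zW'\subset X$, where $W'=E_1+\R e'$. Since $X\subset[g]L$, we have $W'\subset E$.

By induction, $X$ contains $zE(z,W')$. The maximality of $m$ forces $E(z,W')=E$.
\end{proof}

\subsection*{Proof of Theorems \ref{t.main} and \ref{t.manifold}}
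If $g^+\notin\La$, the horosphere of $x$ is properly immersed, so $xW$ is closed. If $g^+$ is parabolic, then $x\R^{d-1}$ is a torus by Lemma \ref{l.cusp}, and $\ov{xW}$ is a subtorus. The conical case is Theorem \ref{t.ind} together with Proposition \ref{p.horo}.

It remains to project the closure $\Y n_{-v}$, where $v\in E^\perp$, to $\M$. Write $n_{-v}o=a_\tau p$, with $p$ on a geodesic through $o$ normal to $\hull\wh E$. The stabilizer $K_E$ of $o$ in $H(E)$ fixes $p$, and $\Y AK_E$ is the whole closed $L$-orbit. So the projection is the image of this orbit under $y\mapsto yp$. It is a properly immersed submanifold, at constant distance from the image of the hull of the closed sphere. \qed

\subsection*{Proof of Theorem \ref{t.H}}
(1) Let $x=[g]$, and let $g\wh E$ be the smallest closed sphere containing $g\wh W$. By \eqref{e.baire}, there is $h\in H(W)$ such that $(gh)^+$ is conical and lies only on closed spheres containing $g\wh W$. Then $\ov{xhW}=\Y$. Since $H(W)=WAK_W$, the set $\Y H(W)=\Y K_W$ is closed. It is therefore the closure of $xH(W)$.

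(2) Let $S_n$ be the closed sphere of $P_n$, and fix a line $U$. Choose a conical $x_n\in\RF$ such that $x_nU$ projects into $P_n$, and whose forward endpoint lies only on closed spheres containing $S_n$. Fix a proper closed sphere $q$. For large $n$, this endpoint lies on no translate of $q$. So \eqref{e.hyp} holds with $m=d-1$, provided $T_n$ grows fast enough.

By Lemma \ref{l.avoid} and Theorem \ref{t.ind}, the orbits $x_nU$ accumulate on a frame whose $U$-orbit is dense in $\RP$. This applies to every subsequence, and $\RP$ projects onto $\M$. \qed

\section{Polynomial blowup in dimension three}\label{s.poly}

In the rest of the paper, $d=3$, $W=U=\{u_s\}$, $v_s=n_{is}$ and $H=\operatorname{PSL}_2(\R)$. Implied constants may depend on $\Ga$ and $\mathsf B$, while exponents depend only on $\Ga$. The parameter $R$ is large. We write $y\approx_\ep\O$ if $y=pk$ with $p\in\O$ and $k=e+O(\ep)$.

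For $k=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and $s\in\R$, we now put
\[
\lambda=a-cs,\qquad Q_k(s)=|\lambda|^2,\qquad P_k(s)=\im\big((b-ds)\bar\lambda\big).
\]
With $s'=\re k^{-1}(s)$, identity \eqref{e.drift} reads
\begin{equation}\label{e.drift3}
ku_{s'}=u_s\begin{pmatrix}\lambda&0\\c&\lambda^{-1}\end{pmatrix}v_{P_k(s)/Q_k(s)} .
\end{equation}
For $k$ near $e$, the norm $\|P_k\|_1$ is comparable to the distance from $k\wh\R$ to $\wh\R$. Similarly, $|q|_g:=\|F_{g,q}|_U\|_1$ is comparable to the distance from $g^{-1}q$ to $\wh\R$, whenever either is small.

\subsection*{A closing lemma}
We regard oriented circles as unit spacelike vectors of $\R^{3,1}$.

\begin{lemma}\label{l.liou}
There is $C_1$ such that the following holds for circles in a fixed compact set.
\begin{enumerate}
\item Distinct circles of complexity at most $R$ are at least $R^{-C_1}$ apart.
\item If two non-commuting elements of word length at most $\log R$ move $q$ by at most $\ep\le R^{-2C_1}$, then $q$ is within $R^{C_1}\ep$ of a circle of complexity at most $R$.
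\end{enumerate}
\end{lemma}

\begin{proof}
The double of the convex core is a hyperbolic manifold of finite volume. So after conjugation, $\Ga$ is defined over a number field \cite[Chapter 3]{MR}. Consider the $8\times4$ matrix with blocks $\gamma_1-1$ and $\gamma_2-1$, where the $\gamma_i$ have word length at most $\log R$. Its minors have denominators and Galois conjugates of size $R^{O(1)}$. So each nonzero polynomial expression in them, of bounded complexity, is at least $R^{-O(1)}$.

If the $\gamma_i$ do not commute, they generate a non-elementary group. The kernel of the matrix then has dimension at most one, and is spanned by a vector of minors. This gives (1). The nonzero singular values of the matrix are at least $R^{-O(1)}$, which gives (2).
\end{proof}

Fix a compact set $\mathsf B_1\subset G$ whose image contains $\K^+$. For $y\in\K^+$, let $\delta(y)$ be the minimum of $|q|_g$ over the lifts $g\in\mathsf B_1$ of $y$ and the circles $q$ of complexity at most $R$. We call $(z,L)$ a \emph{base} if $za_{\log L}\in\K^+$ and $L\ge1$. From here on, $L$ is a length.

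\begin{lemma}\label{l.pair}
Let $y\in\K^+$ satisfy $\delta(y)\ge R^{-3C_1}$. There are a depth $t\ll\log R$, a base $(z,L)$ with $L=R^{c}$ for a constant $c>0$, and a sign $b=\pm1$, such that for $\O=yu_{[-2,2]}a_{-t}$ and all $|s|\le L$,
\[
zu_s\in\O\quad\text{and}\quad zu_sv_b\approx_{1/L}\O .
\]
\end{lemma}

\begin{proof}
Let $y=[g]$ with $g\in\mathsf B_1$, and let $t'=c'\log R$ with $c'$ small. There are $\gg e^{\vartheta t'}$ points $s_i\in[-1,1]$, at mutual distances at least $e^{-t'}$, with $yu_{s_i}\in\K^+$. Put $\ep=e^{-\vartheta t'/12}$. By the pigeonhole principle, $\gg e^{\vartheta t'/2}$ of them satisfy
\[
gu_{s_i}a_{-t'}=\gamma_i\,gu_{s_0}a_{-t'}k_i,\qquad\gamma_i\in\Ga,\quad k_i=e+O(\ep).
\]
The $\gamma_i$ are distinct. They are represented by loops of length $O(t')$ in a fixed compact set, so their word lengths are $O(t')$, and hence at most $\log R$.

An abelian subgroup of $\Ga$ contains only $O(t'^2)$ such elements. Indeed, loxodromic translation lengths are bounded below, and the projection onto a cusp horosphere is Lipschitz outside its horoball. So two of the $\gamma_i$ do not commute.

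The element $\gamma_i$ moves $g\wh\R$ by at most $R^{O(1)}\|P_{k_i}\|_1$. By Lemma \ref{l.liou}(2) and the hypothesis on $\delta(y)$, some $k=k_i$ satisfies
\[
R^{-O(1)}\le\|P_k\|_1\ll\ep .
\]

Put $y'=yu_{s_0}a_{-t'}$. Choose $|s_*|\le1/2$ with $y'u_{s_*}\in\K^+$ and $|P_k(s_*)|\gg\|P_k\|_1$. Define $\ell$ and $b$ by $e^\ell P_k(s_*)=b=\pm1$. Let $z=y'u_{s_*}a_{-\ell}$, $L=\ep^{-1/2}$ and $t=t'+\ell$. For $|s|\le L$ we have $e^\ell P_k(s_*+e^{-\ell}s)=b+O(\ep L)$. Now apply \eqref{e.drift3} at $s_*+e^{-\ell}s$, and multiply by $a_{-\ell}$.
\end{proof}

\subsection*{Families of close returns}
Let $\rho>0$ be small, and put $\mu=\rho^{20}$.

\begin{lemma}\label{l.family}
Let $(z,L)$ be a base with $\mu\ge L^{-\vartheta/200}$. There are a base $(z',\ell)$ with $\ell\ge L^{\vartheta/100}$, and a $\rho^2$-separated set $\mathcal X\subset[-1,1]^3$ of size $\gg\rho^{-\vartheta/2}$, such that $z'u_{[-\ell,\ell]}\subset zu_{[-L,L]}$ and
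\[
z'u_{\ell t}\,v_{\mu(2x_2t-x_3t^2)}\,a_{-2\mu x_1t}\approx_{\mu^2}zu_{[-L,L]}\qquad(x\in\mathcal X,\ |t|\le1).
\]
\end{lemma}

\begin{proof}
For $\ell\ge1/\mu$, put $x(k)=\mu^{-1}(\ell\re c,\ \ell\im a,\ \ell^2\im c)$, and define
\[
\mathcal B(\ell)=\{k:\ |a-1|\le\mu^2,\ |b|\le\mu^2,\ x(k)\in[-1,1]^3\}.
\]
Cut $\mathcal B(\ell)$ into cells, by recording $a$ and $b$ to precision $c_1\mu^2$, and $x(k)$ to precision $c_1\rho^2$, where $c_1$ is a small constant. If $k,k'$ lie in one cell, then $k'^{-1}k\in\mathcal B(\ell/\rho)$. This is read off from the entries of $k'^{-1}k$, which are
\[
c''=a'(c-c')-c'(a-a'),\qquad a''=\frac{a-b'c''}{a'},\qquad b''=b-b'+O(\mu^4).
\]

For a small constant $c_2$, let $\mathcal S\subset[-c_2L,c_2L]$ be a $1$-separated set of $\gg L^\vartheta$ points $s$ with $zu_sa_{\log L}\in\K^+$. Put
\[
f(\ell)=\max_{s'\in\mathcal S}\#\{s\in\mathcal S:zu_s\in zu_{s'}\mathcal B(\ell)\}.
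\]

First, $f(L)=1$. Indeed, if $zu_s=zu_{s'}k$ with $k\in\mathcal B(L)$, then $a_{-\log L}ka_{\log L}=e+O(\mu)$. The injectivity radius is bounded below on $\K^+$. Hence $k=u_{s-s'}$, and so $s=s'$.

Next, let $\ell_0$ be the least number of the form $\rho^jL$ that is at least $L^{\vartheta/100}$. The set $\mathcal B(\ell_0)$ contains a ball of radius $\gg\mu/\ell_0^2$. So $f(\ell_0)\gg L^\vartheta(\mu/\ell_0^2)^6$, and therefore $f(\ell_0)\ge L^{\vartheta/2}$.

It follows that $f(\ell)\ge\rho^{-\vartheta/2}f(\ell/\rho)$ for some $\ell=\rho^jL\in[\ell_0,\rho L]$. Let $z'=zu_{s'}$ realize $f(\ell)$. The elements $k$ that it counts occupy at least $\rho^{-\vartheta/2}$ cells, since each cell contains at most $f(\ell/\rho)$ of them. Let $\mathcal X$ be a maximal $\rho^2$-separated set of their vectors $x(k)$.

For $k\in\mathcal B(\ell)$ and $|t|\le1$, using $d=(1+bc)/a$, we find
\[
Q_k(\ell t)=1-2\mu x_1t+O(\mu^2),\qquad P_k(\ell t)=\mu(2x_2t-x_3t^2)+O(\mu^2).
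\]
Also $c$ and $\im\lambda$ are $O(\mu/\ell)=O(\mu^2)$. The lemma now follows from \eqref{e.drift3}.
\end{proof}

\subsection*{Sums of drifts}
By construction, for $y\in\K^+$ the set $\{s\in[-1,1]:yu_s\in\K^+\}$ carries an affine copy $\sigma$ of a Cantor measure, of diameter $\gg1$. It is uniformly perfect: there is a constant $N$ such that $\sigma(B(x,Nr))\ge2\sigma(B(x,r))$ unless $B(x,Nr)$ contains the support.

For such measures, Rossi--Shmerkin \cite[Proposition 3.1]{RS} prove the following. Given $\eta>0$, there is $\ep>0$, depending only on $\eta$ and $N$, such that at all small scales $2^{-m}$, convolution with the discretization of $\sigma$ multiplies the $\ell^2$ norm of a discrete probability measure by at most $2^{-\ep m}$, provided this norm exceeds $2^{-(1-\eta)m/2}$. The threshold for $m$ depends only on $\eta$, $N$ and the diameter.

Iterating and using Plancherel's formula, we get $j=j(\eta)$ such that $\int_{-T}^T|\wh\sigma|^{2j}\ll T^\eta$. As $\wh\sigma$ is Lipschitz, there is $\kappa_0>0$ such that
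\begin{equation}\label{e.flat}
\begin{gathered}
\text{a $1$-separated subset of $[-T,T]$ on which $|\wh\sigma|\ge T^{-\kappa_0}$}\\
\text{has $O(T^{\vartheta/100})$ points.}
\end{gathered}
\end{equation}

\begin{proposition}\label{p.interval}
Let $y$ and $\O$ be as in Lemma \ref{l.pair}, and let $\rho=R^{-c}$ for a sufficiently small constant $c$. There are a base $(z,1/\rho)$ with $z\in\O$, and an interval $J\subset[-2,2]$ of length $\asymp\rho^{32}$, with the following property. For each $\tau\in J$ there is $\alpha=O(\mu)$ such that
\[
zu_sv_\tau a_\alpha\approx_{\rho^{35}}\O\qquad(|s|\le1/\rho).
\]
\end{proposition}

\begin{proof}
Start from the base of Lemma \ref{l.pair}. We apply Lemma \ref{l.family} a bounded number of times. Each time, we choose $|t|\le1/2$ such that $(z'u_{\ell t},\mu\ell)$ is a base, and continue from there. For $c$ small, the hypothesis of that lemma holds at every stage, and the last length is at least $1/\rho$.

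Along the new arc, $t$ varies by at most $\mu$, so the drift in Lemma \ref{l.family} is constant up to $O(\mu^2)$. Hence the drifts of successive stages can be multiplied, and they commute up to $O(\mu^2)$. For $\iota\in\{0,b\}$, put
\[
\phi^\iota_x(t)=2(x_2-\iota x_1)t-x_3t^2 .
\]
Multiply the drifts by $v_\iota$ on the right, and use $a_\alpha v_\iota=v_{e^\alpha\iota}a_\alpha$. For any choice of points $x^{(i)}$ at the various stages, the last base satisfies
\begin{equation}\label{e.sum}
zu_sv_\tau a_\alpha\approx_{\mu^2}\O,\qquad\tau=\iota+\mu\sum_i\phi^\iota_{x^{(i)}}(t^{(i)}),\quad\alpha=O(\mu).
\end{equation}

At each stage we choose $t$ and a subset $\mathcal X'\subset\mathcal X$. Let $\nu_\iota$ be the law of the sum in \eqref{e.sum}, over the stages so far, when the $x^{(i)}$ are independent and uniform in these subsets. Put
\[
\mathcal E_\iota=\int_{\rho^{-12}\le|\xi|\le\rho^{-16}}|\wh\nu_\iota(\xi)|^2\,d\xi .
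\]
Neither integral increases at any stage. We claim that one of them can be multiplied by at most $\rho^{\kappa_1}$, for a constant $\kappa_1>0$.

Put $y'=z'a_{\log\ell}$, and choose $t_*$ with $1\ll|t_*|\le1/4$ and $y'u_{t_*}\in\K^+$. Consider the slopes $(\phi_x^\iota)'(t_1)$ for the three pairs
\[
(\iota,t_1)=(0,0),\quad(0,t_*),\quad(b,0).
\]
They are linear forms in $x$, with determinant $\gg1$. So for one of these pairs there is $\mathcal X'\subset\mathcal X$, of size $\gg\rho^{-\vartheta/6}$, on which the slopes $m_x$ are $\rho^2$-separated.

Let $\sigma$ be the measure attached to $y'u_{t_1}a_{10\log\rho}$, and take $t=t_1+\rho^{10}s$ with $s\in\operatorname{supp}\sigma$. Each such $t$ gives a new base, as $\mu\le\rho^{10}$. Expand $\phi_x^\iota$ at $t_1$. For $\rho^{-12}\le|\xi|\le\rho^{-16}$,
\[
\int\Big|\operatorname*{avg}_{x\in\mathcal X'}e^{-2\pi i\xi\phi^\iota_x(t)}\Big|^2d\sigma(s)\le\operatorname*{avg}_{x,x'\in\mathcal X'}\big|\wh\sigma\big(\xi\rho^{10}(m_x-m_{x'})\big)\big|+O(\rho^4).
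\]
For fixed $x'$, the arguments of $\wh\sigma$ are $1$-separated and $O(\rho^{-6})$. By \eqref{e.flat}, the right side is at most $\rho^{\kappa_1}$. Integrate against $|\wh\nu_\iota|^2d\xi$, and choose the best $s$. This proves the claim.

After $2\lceil40/\kappa_1\rceil$ stages, one of the measures $\nu=\nu_\iota$ has $\mathcal E_\iota\ll\rho^{24}$. Let $\varphi\ge0$ be a Schwartz function of integral $1$, with $\wh\varphi$ supported in $[-1,1]$. Put $\psi=\nu*(\rho^{-16}\varphi(\rho^{-16}\,\cdot))$. By Cauchy--Schwarz, $\psi=\psi_0+O(\rho^4)$, where $\wh\psi_0$ is supported in $|\xi|\le\rho^{-12}$.

As $\nu$ has bounded support, $\sup\psi\gg1$. Bernstein's inequality gives $|\psi_0'|\ll\rho^{-12}\sup|\psi_0|$. So $\psi\gg1$ on a bounded interval $I$ of length $\asymp\rho^{12}$. On the other hand, $\psi\ll\rho$ at points at distance at least $\rho^{15}$ from $\operatorname{supp}\nu$. Thus $\operatorname{supp}\nu$ is $\rho^{15}$-dense in $I$. Take $J=\iota+\mu I$ in \eqref{e.sum}.
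\end{proof}

\section{Polynomial density}\label{s.rate}

Call a set \emph{$\eta$-dense} if it comes within $O(\eta)$ of every point of $\RP\cap[\mathsf B]$. A \emph{boundary frame} is a frame $[g]$ such that $g\wh\R$ bounds a hole. These frames form finitely many compact $H$-orbits, and we enlarge $\mathsf B$ so that $[\mathsf B]$ contains a neighborhood of them.

\begin{lemma}\label{l.mix}
There is $C_2$ with the following property. Let $f$ lie in a fixed compact subset of $\RF$, and let $\eta$ be small. Suppose that for each $u\in\mathbb C$ with $|u|\le1$ there is $\alpha=O(\eta)$ such that $fn_ua_\alpha\approx_{\eta^{C_2+1}}\O$. Then $\O a_{-t}$ is $\eta$-dense for $t=C_2\log(1/\eta)$.
\end{lemma}

\begin{proof}
The critical exponent $\delta_\Ga$ exceeds $1$, by \cite{BJ}. So by Mohammadi--Oh \cite[Theorem 1.4]{MO}, for smooth functions supported in a fixed compact set,
\[
e^{(2-\delta_\Ga)t}\!\int\Psi_1(xa_t)\Psi_2(x)\,dx=c\,m^{\rm BR}(\Psi_1)\,m^{\rm BR}_*(\Psi_2)+O\big(\mathcal S(\Psi_1)\mathcal S(\Psi_2)e^{-c't}\big).
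\]
Here $c,c'>0$, $\mathcal S$ is a Sobolev norm, and the two Burger--Roblin measures are supported on $\{g^-\in\La\}$ and $\{g^+\in\La\}$. Balls of radius $\eta$ centered in their supports have measure at least $\eta^{O(1)}$, by \cite{SV}.

Take bump functions of radius $\eta$ at $f$ and at a target $z\in\RP\cap[\mathsf B]$. For $C_2$ large, there is $x$ within $\eta$ of $z$ such that $xa_t$ is within $\eta$ of $f$. Write $xa_t=fn_up$, with $p$ lower triangular and $p=e+O(\eta)$. Then $fn_ua_{-t}$ is within $O(\eta)$ of $z$. The error $\eta^{C_2+1}$ in the hypothesis grows by a factor of at most $e^t$.
\end{proof}

\begin{lemma}\label{l.bdry}
There is $\kappa_2>0$ with the following property. Let $y_0$ be a boundary frame, $k=e+O(\ep)$, $|s_0|\le1/2$ and $e^t\ge1/\ep$. Put $\tau=e^tP_k(s_0)$. Then
\[
y'v_\tau\approx_{\ep^{\kappa_2}(1+\tau^2)}y_0k\,u_{[-1,1]}a_{-t}\qquad\text{for all }y'\in y_0H .
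\]
\end{lemma}

\begin{proof}
Apply \eqref{e.drift3} at $s_0+e^{-t}s$ for $|s|\le\ep^{-1/2}$, and multiply by $a_{-t}$. There $e^tP_k=\tau+O(\ep^{1/2})$. This proves the claim for the frames $y'=y_0u_{s_0}a_{-t}u_s$. They form a horocycle arc of length $2\ep^{-1/2}$ in the compact orbit $y_0H$. Such an arc is $O(\ep^{\kappa_2})$-dense in that orbit, by \cite{Bu}. Conjugation by $v_\tau$ multiplies errors by $O(1+\tau^2)$.
\end{proof}

\subsection*{Proof of Theorem \ref{t.rate}}
After changing $R$ and $\kappa$, we may assume that no circle of complexity at most $R^2$ is within $R^D/T$ of $g\wh\R$. We must show that $[g]u_{[-1,1]}a_{-\log T}$ is $R^{-\kappa}$-dense.

By Lemma \ref{l.path}, $[g]$ has a descendant $y_*=[g]u_sa_{-t}\in\K^+$ with $|s|\le1/2$ and $3\le t\ll1$. It satisfies $\delta(y_*)\gg R^D/T$, unless $\delta(y_*)\gg1$. All frames used below are descendants of $y_*$ with parameter at most $4$. They are therefore descendants of $[g]$ with parameter at most $1$.

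\medskip
\emph{Step 1: leaving the circles of low complexity.} We find a descendant $y\in\K^+$, at depth at most $\log(T/R^D)+O(1)$, with $\delta(y)\ge R^{-3C_1}$.

If $y_*$ does not qualify, let $q$ realize $\delta(y_*)$, with polynomial $F$. Choose $|s|\le1$ with $y_*u_s\in\K^+$ and $|F(s)|\gg\delta(y_*)$. Consider the frames $y_*u_sa_{-j}$, $j=0,1,\dots$. Passing from one frame to the next changes complexities by a bounded factor. So by Lemma \ref{l.liou}(1), applied to $R^2$, the minimum $\delta$ is realized by the corresponding translate of $q$ for as long as $\delta<R^{-3C_1}$. During this time $\delta\ge e^j|F(s)|\gg e^jR^D/T$, which proves the claim.

\medskip
\emph{Step 2: density at some depth.} We show that the descendants of $y$ at some depth $O(\log R)$ are $\eta$-dense, where $\eta$ is a fixed negative power of $R$. Take $z$, $J$ and $\O$ from Proposition \ref{p.interval}, and let $\tau_0$ be the midpoint of $J$. In $z$-coordinates, consider the segment
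\[
\{s+i\tau_0:|s|\le1/(4\rho)\}.
\]

Suppose first that it meets $\La$, at $s+i\tau_0$. The frame $zu_sv_{\tau_0}a_{-\log\rho}$ lies in a fixed compact subset of $\RF$. A path from it gives $|s'|\le3/(4\rho)$ such that the frames $zu_{s'}v_{\tau_0}a_{-t}$, $t\ge0$, lie in a fixed compact subset of $\RF$. Let $f$ be the one with $e^t=2/|J|$. By Proposition \ref{p.interval}, for each $|u|\le1$ there is $\alpha=O(\mu)$ with
\[
fn_ua_\alpha\approx_{\rho^3}\O a_{-t}.
\]
So Lemma \ref{l.mix} applies.

Suppose now that the segment lies in a hole, with boundary $q$, and put $y_2=za_{-\log\rho}\in\K^+$. In $y_2$-coordinates, this hole omits $0$ and $\infty$, and contains $[-\frac14,\frac14]+i\rho\tau_0$. Hence $\ep:=|q|_{y_2}\ll\rho$.

We also have $\ep\ge R^{-O(1)}$. Indeed, $y_2$ is a descendant of $y$ at depth $O(\log R)$, and the boundaries of holes that are close to a lift of $y$ in $\mathsf B_1$ have bounded complexity. So a smaller $\ep$ would contradict $\delta(y)\ge R^{-3C_1}$.

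Write $y_2=y_0k$, with $y_0$ a boundary frame and $k=e+O(\ep)$. On $[-1,1]$, the polynomial $P_k$ agrees with that of $q$ up to sign and an error $O(\ep^2)$. By Lemma \ref{l.thick}, there is $|s_0|\le1/2$ such that $|P_k(s_0)|\asymp\ep$ and the sign of $P_k(s_0)$ points away from the hole. Put $\eta=\rho^{\kappa_2/(C_2+4)}$, and choose $t$ so that $\tau=e^tP_k(s_0)$ has absolute value $1/\eta$.

In $y_0$-coordinates, the line $\R+i\operatorname{sign}\tau$ is at distance $1$ from the hole. By Lemma \ref{l.cusp}, it meets $\La$ within bounded distance of $0$. Following a path from there to depth $\log|\tau|$, we find $y'\in y_0H$ such that $f=y'v_\tau$ lies in a fixed compact subset of $\RF$. For $u=s+is'$ with $|u|\le1$, define $\alpha=O(\eta)$ by $e^\alpha\tau=\tau+s'$. Then
\[
fn_ua_\alpha=(y'u_sa_\alpha)v_\tau .
\]
So Lemmas \ref{l.bdry} and \ref{l.mix} apply, and the total depth is $O(\log R)$.

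\medskip
\emph{Step 3: density at every greater depth.} Let $y_0$ be a boundary frame, and let $m$ be the rotation of $\mathbb C$ by the angle $\theta=\eta^{1/2}$. By Step 2, there is a descendant $y_0k$ of $y$, at depth $O(\log R)$, with $k=m+O(\eta)$. On $[-1,1]$ we have $P_k(s)=\theta s+O(\theta^2)$.

Let $t\ge\log(4/\theta)$ be arbitrary. Then $e^tP_k$ takes every value in $[-1,1]$ on $[-\frac12,\frac12]$. By Lemma \ref{l.bdry},
\[
y_0n_u\approx_{\theta^{\kappa_2}}y_0k\,u_{[-1,1]}a_{-t}\qquad(|u|\le1).
\]
Apply Lemma \ref{l.mix} with $f=y_0$ and $\eta'=\theta^{\kappa_2/(C_2+1)}$. We conclude that the descendants of $y$ are $\eta'$-dense at every depth greater than $C_3\log R$, for a constant $C_3$. For $D>C_3$, this includes the depth $\log T$ below $[g]$, by Step 1. As $\eta'$ is a fixed negative power of $R$, the theorem follows. \qed

\begin{thebibliography}{99}
\bibitem{BO} Y. Benoist, H. Oh, \emph{Geodesic planes in geometrically finite acylindrical 3-manifolds}, Ergodic Theory Dynam. Systems 42 (2022).
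\bibitem{BJ} C. Bishop, P. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. 179 (1997).
\bibitem{Bo} B. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. 113 (1993).
\bibitem{Br} M. Brin, \emph{Topological transitivity of one class of dynamic systems and flows of frames on manifolds of negative curvature}, Funct. Anal. Appl. 9 (1975).
\bibitem{Bu} M. Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J. 61 (1990).
\bibitem{Dal} F. Dal'bo, \emph{Topologie du feuilletage fortement stable}, Ann. Inst. Fourier 50 (2000).
\bibitem{Da} S. G. Dani, \emph{Bounded orbits of flows on homogeneous spaces}, Comment. Math. Helv. 61 (1986).
\bibitem{DM} S. G. Dani, G. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993).
\bibitem{Fe} D. Ferte, \emph{Flot horosph\'erique des rep\`eres sur les vari\'et\'es hyperboliques de dimension 3 et spectre des groupes kleiniens}, Bull. Braz. Math. Soc. 33 (2002).
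\bibitem{KL} D. M. Kim, M. Lee, \emph{Horocycles in hyperbolic 3-manifolds with round Sierpi\'nski limit sets}, arXiv:2501.14067.
\bibitem{KLW} D. Kleinbock, E. Lindenstrauss, B. Weiss, \emph{On fractal measures and Diophantine approximation}, Selecta Math. 10 (2004).
\bibitem{LO} M. Lee, H. Oh, \emph{Orbit closures of unipotent flows for hyperbolic manifolds with Fuchsian ends}, Geom. Topol. 28 (2024).
\bibitem{LMa} E. Lindenstrauss, G. Margulis, \emph{Effective estimates on indefinite ternary forms}, Israel J. Math. 203 (2014).
\bibitem{LM} E. Lindenstrauss, A. Mohammadi, \emph{Polynomial effective density in quotients of $\H^3$ and $\H^2\times\H^2$}, Invent. Math. 231 (2023).
\bibitem{LMW} E. Lindenstrauss, A. Mohammadi, Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, Ann. of Math. 204 (2026).
\bibitem{MR} C. Maclachlan, A. Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Springer, 2003.
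\bibitem{Ma} G. Margulis, \emph{Indefinite quadratic forms and unipotent flows on homogeneous spaces}, Banach Center Publ. 23 (1989).
\bibitem{MMO1} C. McMullen, A. Mohammadi, H. Oh, \emph{Geodesic planes in hyperbolic 3-manifolds}, Invent. Math. 209 (2017).
\bibitem{MMO2} C. McMullen, A. Mohammadi, H. Oh, \emph{Horocycles in hyperbolic 3-manifolds}, Geom. Funct. Anal. 26 (2016).
\bibitem{Mi} N. Miller, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds}, arXiv:2610.23594.
\bibitem{MO} A. Mohammadi, H. Oh, \emph{Matrix coefficients, counting and primes for orbits of geometrically finite groups}, J. Eur. Math. Soc. 17 (2015).
\bibitem{Ra} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).
\bibitem{RS} E. Rossi, P. Shmerkin, \emph{On measures that improve $L^q$ dimension under convolution}, Rev. Mat. Iberoam. 36 (2020).
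\bibitem{Sh} N. Shah, \emph{Closures of totally geodesic immersions in manifolds of constant negative curvature}, in Group theory from a geometrical viewpoint, World Scientific, 1991.
\bibitem{SV} B. Stratmann, S. Velani, \emph{The Patterson measure for geometrically finite groups with parabolic elements, new and old}, Proc. London Math. Soc. 71 (1995).
\bibitem{Wi} D. Winter, \emph{Mixing of frame flow for rank one locally symmetric spaces and measure classification}, Israel J. Math. 210 (2015).
\end{thebibliography}

\end{document}
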